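\documentclass[reqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand\ZZ{\mathbb{Z}}
\renewcommand\Pr{\mathbb{P}}
\newcommand\E{\mathbb{E}}
\newcommand\cC{\mathcal{C}}
\newcommand\cF{\mathcal{F}}
\newcommand\cG{\mathcal{G}}
\newcommand\cH{\mathcal{H}}
\newcommand\cP{\mathcal{P}}
\newcommand\cX{\mathcal{X}}
\newcommand\cY{\mathcal{Y}}
\newcommand\la{\lambda}
\newcommand\eps{\varepsilon}
\newcommand\lr{\leftrightarrow}
\newcommand\rad{\operatorname{rad}}

\begin{document}
\title{Fisher's law for critical percolation in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
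Let $\cC$ be the cluster of the origin in critical bond percolation on $\ZZ^3$. Scaling theory, going back to Fisher in 1967, is formulated in terms of the point probabilities $\Pr(|\cC|=n)$, while the known estimates in three dimensions concern the tail $\Pr(|\cC|\ge n)$. We prove that $\Pr(|\cC|=n)$ has the order of $\Pr(|\cC|\ge n)/n$ for every $n$, and that its $j$th difference is smaller by a further factor $O(n^{-j})$. Thus the Fisher exponent $\tau$ exists if and only if the tail exponent $\delta$ does, and then $\tau=2+1/\delta$. Starting from recent one-arm and volume estimates of Guo, Li and Zeng, we show that a large cluster has many dead ends at every smaller scale, and that these can be resampled independently. No scaling limit is needed.
\end{abstract}

\section{Introduction and results}

This paper determines the order of the probability that a critical percolation cluster in three dimensions has exactly $n$ vertices. The result has two readings. It shows that the two customary definitions of the cluster size exponent agree, and it is a local limit theorem for a random variable whose limiting distribution is not known to exist.

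We work with nearest-neighbour bond percolation on $\ZZ^3$ at the critical probability $p=p_c$. Let $\cC$ be the vertex set of the open cluster of the origin, and set
\[
 q_n=\Pr(|\cC|=n)\hbox{\quad and\quad} Q_n=\Pr(|\cC|\ge n).
\]
The basic prediction of scaling theory~\cite{Fisher,Stauffer} is that $q_n/n$, the number of clusters of size $n$ per vertex, decays like $n^{-\tau}$, where $\tau$ is the \emph{Fisher exponent}. In the same spirit, Grimmett~\cite[Section 9.1]{Grimmett} defines $\delta$ by $q_n\approx n^{-1-1/\delta}$. Most rigorous work uses instead the weaker relation $Q_n\approx n^{-1/\delta}$. Passing from $q_n$ to $Q_n$ is a matter of summation. To go back, one has to show that the distribution neither favours nor avoids particular values.

In sufficiently high dimensions, Hara and Slade~\cite{HS} used the lace expansion to prove that $q_n$ is asymptotic to a multiple of $n^{-3/2}$. In three dimensions even the tail was out of reach until this year, when Feng~\cite{Feng} proved that it decays polynomially, and Guo, Li and Zeng~\cite{GLZ} found its order in terms of the one-arm probability. We obtain the corresponding estimates for the individual terms $q_n$.

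To state them we need some notation. Write $|x|$ for the $\ell^\infty$ norm, $B(x,r)$ for the set of vertices $y$ with $|y-x|\le r$, and $S(x,r)$ for the set of those with $|y-x|=r$. We omit $x$ when it is the origin, and round radii down to integers. Let
\[
 A_R=\{0\lr S(R)\},\qquad \pi(R)=\Pr(A_R),\qquad s(R)=R^3\pi(R).
\]
A cluster of radius $R$ typically has about $s(R)$ vertices, so the radius corresponding to volume $n$ is
\[
 R_n=\min\{R\ge1: s(R)\ge n\}.
\]
Throughout, $c$ and $C$ are positive constants that may change from line to line, $f\asymp g$ means that $cg\le f\le Cg$, and $\Delta q_n=q_{n+1}-q_n$.

\begin{theorem}\label{thmain}
For critical bond percolation on $\ZZ^3$ we have
\begin{equation}\label{main1}
 q_n\asymp \frac{Q_n}{n}\asymp \frac1{R_n^3}
\end{equation}
uniformly in $n\ge1$. Moreover, for every $j\ge1$ there is a constant $C_j$ such that
\begin{equation}\label{main2}
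 |\Delta^jq_n|\le C_j\,q_n/n^j\qquad(n\ge1).
\end{equation}
In particular, $q_{n+1}/q_n=1+O(1/n)$.
\end{theorem}

The theorem does not assume that any critical exponent exists. It has the following two consequences.

\begin{corollary}\label{cexp}
There is an $\eps>0$ such that $cn^{-3/2+\eps}\le q_n\le Cn^{-1-\eps}$ for all $n$. If one of the three relations
\[
 q_n/n=n^{-\tau+o(1)},\qquad Q_n=n^{-1/\delta+o(1)},\qquad \pi(R)=R^{-\rho+o(1)}
\]
holds, then so do the other two, with
\[
 \tau=2+\frac1\delta=1+\frac3{3-\rho}.
\]
\end{corollary}

\begin{corollary}\label{cllt}
Every sequence of integers $n\to\infty$ has a subsequence along which
\[
 n\,q_{\lfloor xn\rfloor}/Q_n\to f(x)
\]
locally uniformly for $x>0$, where $f$ is infinitely differentiable and strictly positive, and $\int_1^\infty f=1$. If $Q_n$ is regularly varying with index $-1/\delta$, then $q_n\sim Q_n/(\delta n)$.
\end{corollary}

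\begin{remark}\label{rinput}
Apart from standard inequalities, we use two estimates from the preprint~\cite{GLZ}, stated as Theorem~\ref{thGLZ} below. Their proof there relies on an annulus estimate from a companion paper, which the authors list as in preparation. We use those two estimates only as stated, and give the deduction of our results from them in full. We do not prove that the exponents exist; this remains open. Numerically, $\rho\approx0.477$~\cite{WZZGD}, corresponding to $\tau\approx2.189$.
\end{remark}

\subsection{Comparison to related results}

The estimate $Q_n\asymp\pi(R_n)$ was proved in the plane by Kesten~\cite{Kesten}, in general dimension under hypotheses on crossings and arms by Borgs, Chayes, Kesten and Spencer~\cite{BCKS}, and on $\ZZ^3$ in~\cite{GLZ}. It determines the order of the average of $q_m$ over $n\le m\le Cn$ for a large constant $C$, but gives no lower bound on any one term, and no upper bound better than $q_n\le Q_n$. The distinction is a real one: on the hierarchical diamond lattice, the point probabilities of the cluster radius have no exponent although the tail does~\cite{Neroli}.

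Madras~\cite{Madras} proved ratio limit theorems for weighted lattice clusters by exchanging patterns of bounded size. In a cluster of size $n$, such exchanges produce fluctuations of order $\sqrt n$. Theorem~\ref{thmain} asserts smoothness on the scale $n$, and for this we have to exchange pieces of all sizes.

The closest earlier work is that of van den Berg and Conijn on large critical clusters in a planar box. In~\cite{BC1} they show that the size of the largest cluster lies in any given macroscopic interval with probability bounded away from zero, and in~\cite{BC2} that it is unlikely that any cluster has its size in a given short macroscopic interval. They condition on open circuits, whose interiors contribute independently to the volume. Our proof also seeks independent local contributions, and our lower bound also steers the volume into a prescribed interval. But circuits separate nothing in $\ZZ^3$, and we need to reach intervals of length one.

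In place of circuits we use boxes from which there are no two disjoint long open paths. Nothing outside the neighbourhood of such a box depends on its contents. We condition on a reduced configuration that still identifies these boxes, so that what remains is a sum of independent terms. This device is the smoothing argument used by Bollob\'as and Riordan~\cite{BR} for the giant component of a random hypergraph; Lemma~\ref{lhigh} below, where the sum is binomial, is close to their use of it. Smoothing at a succession of scales was used for Quicksort by Bollob\'as, Fill and Riordan~\cite{BFR}.

\subsection{A conditional formulation}

We shall deduce Theorem~\ref{thmain} from a statement about the cluster inside a box. An edge is \emph{in} a set if both its ends are. Let $\cC_R$ be the cluster of the origin formed by the open edges in $B(R)$.

Let $\cH_R$ be the $\sigma$-field generated by the set $\cC_R\cap S(R)$ together with all the \emph{other} clusters of $B(R)$ that meet $S(R)$, regarded as graphs. Let $\cG_R$ be generated by $\cH_R$ and the states of the edges not in $B(R)$. Then $A_R\in\cH_R$. Also, the set $\cC\setminus\cC_R$ is $\cG_R$-measurable, since after its last visit to $\cC_R$ an open path uses only edges recorded in $\cG_R$. The next result says that, even given all this information, the size of $\cC_R$ is smooth.

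\begin{theorem}\label{thsmooth}
There is a constant $\gamma>0$ with the following property. For every $R\ge1$ and $t\in[-\pi,\pi]$ there is a random variable $\Psi\in[0,1]$, determined by the edges in $B(R)$, such that
\begin{equation}\label{sm1}
 \bigl|\E\bigl[e^{(h+it)|\cC_R|}\bigm|\cG_R\bigr]\bigr|
 \le \E\bigl[e^{h|\cC_R|}\Psi\bigm|\cG_R\bigr]
\end{equation}
for all $0\le h\le 1/s(R)$, and
\begin{equation}\label{sm2}
 \E[\Psi;A_R]\le C\pi(R)\exp\bigl(-c(|t|s(R))^\gamma\bigr).
\end{equation}
\end{theorem}

Section~\ref{sec_pre} collects the percolation estimates we need, and Section~\ref{sec_dead} introduces dead ends. Theorem~\ref{thsmooth} is proved in Section~\ref{sec_smooth}. In Section~\ref{sec_main} we deduce the upper bounds in Theorem~\ref{thmain} by Fourier inversion, and the lower bound by pruning a cluster that is too large, one dead end at a time.

\section{Percolation preliminaries}\label{sec_pre}

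We use the Harris and BK inequalities freely; see~\cite{Grimmett}. Set
\[
 W(r,R)=\Pr(B(r)\lr S(R)).
\]
The following statements are (1.1) and the second part of (1.5) in Theorems~1.1 and~1.2 of~\cite{GLZ}.

\begin{theorem}[Guo, Li and Zeng]\label{thGLZ}
There are constants $0<\kappa\le a<1$ such that
\begin{equation}\label{arm}
 c(r/R)^a\le \frac{\pi(R)}{\pi(r)}\asymp W(r,R)\le C(r/R)^\kappa
\end{equation}
for all $1\le r\le R$, and
\begin{equation}\label{lowtail}
 \Pr\bigl(|\cC_R|<s(R)/\alpha\bigm|A_R\bigr)\le C\exp\bigl(-c\alpha^{1/(2-\kappa)}\bigr)
\end{equation}
for all $R\ge1$ and $\alpha\ge1$.
\end{theorem}

By \eqref{arm}, $\cC$ is almost surely finite, and changing $R$ by a bounded factor changes $\pi(R)$ by a bounded factor. Also,
\begin{equation}\label{sgrow}
 c(R/r)^2\le s(R)/s(r)\le (R/r)^3\qquad(1\le r\le R).
\end{equation}
Hence $s(R_n)\asymp n$, so that $\pi(R_n)/n\asymp R_n^{-3}$, and
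\begin{equation}\label{Rgrow}
 c(m/n)^{1/3}\le R_m/R_n\le C(m/n)^{1/2}\qquad(1\le n\le m).
\end{equation}

We need upper tail bounds both for the number of vertices of $\cC$ in a region and for the number of small boxes that it meets. The tree-splitting argument in the next proof is that of Hutchcroft~\cite{Hutchcroft}.

\begin{lemma}\label{lsplit}
Let $1\le r\le R$, let $\cP$ be a family of disjoint translates of $B(r)$ whose centres lie in a translate of $B(R)$, and set $\sigma=s(R)/s(r)$. Alternatively, let $\cP$ be a family of single vertices in a translate of $B(R)$, and set $\sigma=s(R)$. If $N$ is the number of members of $\cP$ that meet $\cC$, then for $\alpha\ge1$ we have
\[
 \Pr(N\ge\alpha\sigma)\le Ce^{-c\alpha}\,\Pr(N\ge\sigma).
\]
\end{lemma}
\begin{proof}
In the case of single vertices take $r=1$. If two members of $\cP$ have centres at distance $D\ge6r$, then a connection between them crosses two disjoint annuli, and so has probability at most $W(r,D/3)^2\le C(\pi(D)/\pi(r))^2$. Summing over dyadic $D$, and using \eqref{arm} and $2a<3$, we see that the expected number of members joined to a given one, including itself, is at most
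\begin{equation}\label{twopt}
 C\sum_{r\le D\le 4R}(D/r)^3\bigl(\pi(D)/\pi(r)\bigr)^2\le C(R/r)^3\bigl(\pi(R)/\pi(r)\bigr)^2.
\end{equation}
So the expected number of ordered pairs of joined members is at most $C\sigma^2$. Let $E_m$ be the event that some open cluster meets at least $m$ members. Then $\Pr(E_m)\le C\sigma^2/m^2$. Since $\sigma\ge c$, we can fix an integer $m$ with $\sigma\le m\le C\sigma$ and $\Pr(E_m)\le1/e$.

Suppose that $N\ge(6j+1)m$, where $j\ge1$. Take a finite open tree, rooted at the origin, that meets this many members. Choose a vertex, as far from the root as possible, whose subtree of descendants (including itself) meets at least $m$ members. This subtree meets at most $1+6(m-1)<6m$ members. We may therefore delete it and repeat, $j$ times in all. This gives $j+1$ vertex-disjoint open trees, each meeting at least $m$ members, and one containing the origin. By the BK inequality,
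\[
 \Pr(N\ge(6j+1)m)\le e^{-j}\,\Pr(N\ge m),
\]
and the lemma follows.
\end{proof}

If all members of $\cP$ are disjoint from $B(\ell)$, then $N\ge\sigma$ implies $A_\ell$, so
\begin{equation}\label{fartail}
 \Pr(N\ge\alpha\sigma)\le C\pi(\ell)e^{-c\alpha}\qquad(\alpha\ge1).
\end{equation}
Also, \eqref{twopt} gives $\E|\cC\cap B(R)|\le Cs(R)\pi(R)$. By Markov's inequality and Lemma~\ref{lsplit},
\begin{equation}\label{neartail}
 \Pr\bigl(|\cC\cap B(R)|\ge\alpha s(R)\bigr)\le C\pi(R)e^{-c\alpha}\qquad(\alpha\ge1).
\end{equation}
Markov's inequality also gives the known bound
\begin{equation}\label{Qup}
 Q_n\le\pi(R_n)+\Pr\bigl(|\cC\cap B(R_n)|\ge n\bigr)\le C\pi(R_n).
\end{equation}

\section{Dead ends}\label{sec_dead}

By \eqref{arm} we may fix an integer $K\ge2$ such that $W(r,Kr)\le1/2$ for all $r\ge1$. Let $r\ge1$ and $\ell>Kr$ be integers. To a vertex $x$ we associate its \emph{inner box} $B(x,r)$, its \emph{outer box} $B(x,\ell)$, and its \emph{core}, which is the set of edges in $B(x,Kr)$.

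Call $x$ a \emph{fork} if there are two edge-disjoint open paths from $B(x,Kr)$ to $S(x,\ell)$, and a \emph{dead end} otherwise. Which of these holds depends only on the edges of the outer box that are not in the core. A dead end remains a dead end when edges are closed. By the BK inequality and \eqref{arm},
\begin{equation}\label{fork}
 \Pr(x\hbox{ is a fork})\le W(Kr,\ell)^2\le w,\hbox{\quad where\quad} w=C\bigl(\pi(\ell)/\pi(r)\bigr)^2.
\end{equation}

\begin{lemma}\label{llocal}
Suppose that $x$ is a dead end, and that $y$ and $y'$ lie outside its outer box. Then changing the states of edges in the core of $x$ does not affect whether $y\lr y'$. The same holds for connections within any given set of vertices.
\end{lemma}
\begin{proof}
The vertex $x$ is a dead end both before and after the change. In neither configuration can a self-avoiding open path from $y$ to $y'$ visit $B(x,Kr)$, since it would then contain two edge-disjoint paths from $B(x,Kr)$ to $S(x,\ell)$.
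\end{proof}

Call $x$ \emph{sealed} if there is no open path from $B(x,r)$ to $S(x,Kr)$. This is a decreasing event, determined by the core, and of probability at least $1/2$. The next lemma seals a vertex by closing edges, at a bounded cost in probability.

\begin{lemma}\label{lseal}
There is a random map $T_x$ on configurations that depends only on the core of $x$ and on independent randomness, and acts only by closing edges of the core, such that $x$ is always sealed in $T_x\omega$. If $\omega$ has law $\Pr$, then $T_x\omega$ has law $\Pr(\,\cdot\mid x\hbox{ is sealed})$. If the law of $\omega$ is at most $D\,\Pr$, then that of $T_x\omega$ is at most $2D\,\Pr$.
\end{lemma}
\begin{proof}
Let $\mu$ be the law of the configuration in the core, and $\nu$ its conditional law given that $x$ is sealed. By Harris's inequality, $\mu$ stochastically dominates $\nu$. By Strassen's theorem there is a coupling $(\zeta,\zeta^-)$ of $\mu$ and $\nu$ with $\zeta^-\le\zeta$. Let $T_x$ replace $\zeta$ by a sample from the conditional law of $\zeta^-$ given $\zeta$. The last statement holds because $\nu\le2\mu$, and because $T_x$ acts on measures as a positive linear map.
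\end{proof}

\section{Proof of Theorem~\ref{thsmooth}}\label{sec_smooth}

Write $z=h+it$ and $\la=|t|s(R)$. If $\la$ is bounded we may take $\Psi=1$. So we assume throughout that $\la$ exceeds a large constant. Then $R$ is large and $0\le h\le|t|$.

We shall use the following inequality twice. If $b\ge b'>0$ and $|\phi|\le\pi$, then
\begin{equation}\label{elem}
 |b+b'e^{i\phi}|\le b+b'-b'\phi^2/\pi^2.
\end{equation}
Indeed, the square of the left-hand side is $(b+b')^2-2bb'(1-\cos\phi)$, while $b/(b+b')\ge1/2$ and $1-\cos\phi\ge2\phi^2/\pi^2$.

The idea is to find many parts of the cluster that can be resampled independently, each changing the size by an amount not much less than $1/|t|$. When $|t|$ is not too small, single vertices will do.

\begin{lemma}\label{lhigh}
The conclusion of Theorem~\ref{thsmooth} holds when $R^{-1/3}\le|t|\le\pi$, for any $0<\gamma\le1/9$.
\end{lemma}
\begin{proof}
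Let $e_1=(1,0,0)$. For $v\in(2\ZZ)^3$ with $0<|v|<R$, let $e_v$ be the edge from $v$ to $v+e_1$. Call $v$ \emph{pendant} if the other five edges at $v$ are closed, and $v+e_1$ is joined to the origin by an open path in $B(R)$ avoiding $v$. Let $N$ be the number of pendant vertices.

If $v$ is pendant, then changing the state of $e_v$ alters neither the set of pendant vertices nor the information in $\cG_R$. It just adds $v$ to $\cC_R$ or removes it. So, given the set of pendant vertices and the states of all edges other than the corresponding $e_v$, the size $|\cC_R|$ is a constant plus a binomial random variable with parameters $N$ and $p$. By \eqref{elem},
\[
 |1-p+pe^z|\le(1-ct^2)(1-p+pe^h).
\]
Thus \eqref{sm1} holds with $\Psi=(1-ct^2)^N$.

To estimate $N$, reveal the edges in $B(m)$ successively for $m=10,20,\ldots$, while $m\le R-10$. If $A_m$ holds, choose $y\in\cC_m\cap S(m)$. There is a $v\in(2\ZZ)^3$ with $m+4\le|v|\le m+6$, and a path of bounded length from $y$ to $v+e_1$ that avoids $v$ and, apart from $y$, lies in $B(m+10)\setminus B(m)$. With conditional probability at least $c$, this path is open and the five edges at $v$ other than $e_v$ are closed. In that case $v$ is pendant.

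On $A_R$ all these trials take place. Comparison with a binomial distribution therefore gives $\Pr(A_R,\ N\le cR)\le Ce^{-cR}$. Since $\pi(R)\ge c/R$, it follows that
\[
 \E[\Psi;A_R]\le Ce^{-cR}+\pi(R)e^{-ct^2R}\le C\pi(R)\exp(-cR^{1/3}).
\]
As $\la\le\pi R^3$, this proves \eqref{sm2}.
\end{proof}

For the rest of the section, suppose that $|t|<R^{-1/3}$. Then $\la\le R^3$, and so $1/|t|\ge\la^{1/9}$. Set
\[
 u=\la^{\kappa/200},
\]
let $\ell$ be the largest integer with $u\,s(\ell)\le1/|t|$, and let $r=\lfloor\ell u^{-4/\kappa}\rfloor=\lfloor\ell\la^{-1/50}\rfloor$. By \eqref{sgrow},
\begin{equation}\label{scales}
 u\la\le s(R)/s(\ell)\le8u\la.
\end{equation}
In particular $\ell^3\ge s(\ell)\ge\la^{1/9}/(8u)$, so $\ell\ge c\la^{1/30}$. As $\la$ is large, we obtain from this, \eqref{sgrow} and \eqref{arm} that
\begin{equation}\label{scales2}
\begin{gathered}
 r\ge1,\qquad Kr<\ell\le R/10,\qquad r/\ell\asymp u^{-4/\kappa}=\la^{-1/50},\\
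 R/r\le C\la,\qquad \pi(\ell)\le C\la\,\pi(R).
\end{gathered}
\end{equation}
We use the terminology of Section~\ref{sec_dead} with these values of $r$ and $\ell$. Let
\[
 \cX=\{x\in(2r+1)\ZZ^3:\ 3\ell<|x|\le R/2+r\}.
\]
We call the elements of $\cX$ \emph{centres}. Their inner boxes are disjoint and cover $B(R/2)\setminus B(4\ell)$, and their outer boxes lie in $B(R-1)\setminus B(2\ell)$. For a centre $x$, set
\[
 Y_x=|\cC_R\cap B(x,r)|\hbox{\quad and\quad}X_x=|\cC_R\cap B(x,\ell)|.
\]
Call $x$ \emph{useful} if it is a dead end with
\[
 Y_x\ge s(r)/u^3\hbox{\quad and\quad}X_x\le1/|t|,
\]
and let $M$ be the number of useful centres. Finally, set
\[
 \theta=\frac1{100}\bigl(|t|s(r)/u^3\bigr)^2.
\]
Note that $\theta<1$, since $|t|s(r)\le C/u$.

\begin{lemma}\label{lswitch}
Inequality \eqref{sm1} holds with $\Psi=\exp\bigl(-c\theta(r/\ell)^6M\bigr)$.
\end{lemma}
\begin{proof}
First fix a set $\cY\subseteq\cX$ of centres with disjoint outer boxes. Call $x\in\cY$ \emph{active} if it is a dead end and the origin is joined to $B(x,Kr)$ in $B(R)$. Every useful centre in $\cY$ is active. Let $\cF$ be generated by the set of active centres and the states of all edges outside their cores.

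Suppose that we change the core of an active centre $x$. This does not affect which members of $\cY$ are dead ends, or whether the origin is joined to $B(x,Kr)$ in $B(R)$. By Lemma~\ref{llocal} it does not affect $\cC_R\setminus B(x,\ell)$. So the set of active centres is unchanged. It follows that, given $\cF$, the active cores are independent, each with its original law $\mu$. It also follows that
\[
 |\cC_R|=U+\sum_{x\ \mathrm{active}}X_x,
\]
where $U$ is $\cF$-measurable and, given $\cF$, the pair $(X_x,Y_x)$ is a function of the core of $x$ alone.

We claim that $\cG_R\subseteq\cF$. We have just seen that the change leaves $\cC_R\cap S(R)$ as it was. Moreover, neither before nor after the change can another cluster of $B(R)$ meet both $S(R)$ and $B(x,Kr)$, since together with $\cC_R$ it would make $x$ a fork. So the other clusters meeting $S(R)$ are also unchanged, proving the claim.

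Condition on $\cF$, fix an active $x$, and regard $X=X_x$ and $Y=Y_x$ as functions of the core. Let $(\zeta,\zeta^-)$ be the coupling of $\mu$ and $\nu$ from the proof of Lemma~\ref{lseal}. Passing from $\zeta$ to $\zeta^-$ adds no vertex to $\cC_R$, and removes all its vertices in the inner box. Hence, if $x$ is useful in $\zeta$, then
\begin{equation}\label{phase}
 |t|s(r)/u^3\le|t|\bigl(X(\zeta)-X(\zeta^-)\bigr)\le1
 \hbox{\quad and\quad} e^{hX(\zeta^-)}\ge e^{hX(\zeta)-1}.
\end{equation}
Since $\nu\le2\mu$, the measure $\mu'=2\mu-\nu$ is a probability measure, and $\mu=(\mu+\nu+\mu')/3$. Thus
\[
 \int e^{zX}\,d\mu=\frac13\E\bigl[e^{zX(\zeta)}+e^{zX(\zeta^-)}\bigr]+\frac13\int e^{zX}\,d\mu'.
\]
Apply \eqref{elem} and \eqref{phase} when $x$ is useful in $\zeta$, and the triangle inequality everywhere else. As $3e\pi^2<100$, this gives
\[
 \Bigl|\int e^{zX}\,d\mu\Bigr|\le\int e^{hX}\bigl(1-\theta\mathbf{1}_{\{x\ \mathrm{useful}\}}\bigr)\,d\mu.
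\]
Multiplying over the active centres, and then taking conditional expectations given $\cG_R$, we obtain
\begin{equation}\label{fixedY}
 \bigl|\E[e^{z|\cC_R|}\mid\cG_R]\bigr|\le\E\bigl[e^{h|\cC_R|}(1-\theta)^{M(\cY)}\bigm|\cG_R\bigr],
\end{equation}
where $M(\cY)$ is the number of useful centres in $\cY$.

We now choose $\cY$ at random, independently of the configuration. Give the centres independent uniform labels in $[0,1]$, and put $x$ into $\cY$ if its label is the smallest among the centres within distance $2\ell$ of $x$. The chosen centres have disjoint outer boxes. Each centre is chosen with probability at least $c(r/\ell)^3$, and these events are independent for centres at mutual distances greater than $4\ell$. Among the $M$ useful centres there are at least $c(r/\ell)^3M$ at such mutual distances. Hence the average of $(1-\theta)^{M(\cY)}$ over $\cY$ is at most $\exp(-c\theta(r/\ell)^6M)$. Averaging \eqref{fixedY} completes the proof.
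\end{proof}

It remains to show that useful centres are plentiful. The reason is that a vertex of a large cluster is unlikely to have a second long path passing nearby, so most of the volume lies in the inner boxes of dead ends.

\begin{lemma}\label{lmany}
We have $\Pr(A_R,\ M<c\la/u)\le C\pi(R)e^{-c\sqrt u}$.
\end{lemma}
\begin{proof}
Partition $\cX$ into at most $C(\ell/r)^3$ classes, in each of which the outer boxes are disjoint. Set $n_0=us(R)/s(\ell)$, and define $w$ as in \eqref{fork}. Consider the following conditions.
\begin{itemize}
\item[(a)] $|\cC_R\cap B(R/2)|\ge s(R)/u$.
\item[(b)] $|\cC\cap B(4\ell)|\le us(\ell)$.
\item[(c)] $Y_x\le us(r)$ and $X_x\le us(\ell)$ for every centre $x$.
\item[(d)] The cluster $\cC$ meets at most $us(R)/s(r)$ inner boxes, and at most $n_0$ outer boxes from each class.
\item[(e)] In each class, at most $2n_0w$ forks have an outer box that meets $\cC$.
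\end{itemize}
By \eqref{lowtail} at radius $R/2$, the probability that $A_R$ holds and (a) fails is at most $C\pi(R)e^{-c\sqrt u}$. There are at most $C\la^3$ centres. So by \eqref{neartail} and \eqref{fartail}, the probability that one of (b), (c) and (d) fails is at most $C\la^3\pi(\ell)e^{-cu}$.

For (e), fix a class. First reveal all edges that lie in none of its outer boxes; these determine $A_\ell$. Then, as long as some unexamined outer box of the class is joined to the origin by revealed open edges, examine such a box by revealing all its edges. The boxes examined are exactly those that meet $\cC$. Given the past, the centre of each is a fork with probability at most $w$. By a Chernoff bound, the probability that $A_\ell$ holds and that more than $2n_0w$ forks occur among the first $n_0$ boxes examined is at most $\pi(\ell)e^{-n_0w/3}$. By \eqref{arm}, \eqref{scales} and \eqref{scales2},
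\[
 n_0w\ge c\la(r/\ell)^2\ge u.
\]
Sum over the classes, and recall that $\pi(\ell)\le C\la\pi(R)$ and that $u$ is a fixed power of $\la$. We find that the probability that $A_R$ holds and one of (a)--(e) fails is at most $C\pi(R)e^{-c\sqrt u}$.

Now suppose that (a)--(e) hold. We count the vertices of $\cC_R\cap B(R/2)$ that are not in the inner box of a useful centre. By (b), at most $us(\ell)\le s(R)/\la$ lie in $B(4\ell)$. By (d), at most $s(R)/u^2$ lie in inner boxes with $Y_x<s(r)/u^3$. By (c) and (e), the number in inner boxes of forks is at most
\[
 C\Bigl(\frac\ell r\Bigr)^3n_0w\,us(r)\le Cu^2s(R)\frac{\pi(\ell)}{\pi(r)}
 \le Cu^2s(R)\Bigl(\frac r\ell\Bigr)^\kappa\le\frac{Cs(R)}{u^2}.
\]
By (c), every centre satisfies $X_x\le1/|t|$, so there are no others.

Hence, by (a), the inner boxes of useful centres contain at least $s(R)/(2u)$ vertices of $\cC_R$. Each contains at most $us(r)\le Cus(\ell)$, so $M\ge c\la/u$ by \eqref{scales}.
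\end{proof}

\begin{proof}[Proof of Theorem~\ref{thsmooth}]
Take $\gamma=\kappa/400$, so that $\sqrt u=\la^\gamma$. By Lemma~\ref{lhigh} we may assume that $|t|<R^{-1/3}$. Define $\Psi$ as in Lemma~\ref{lswitch}. By \eqref{sgrow} and \eqref{scales} we have $|t|s(r)\ge c(r/\ell)^3/u$, and so $\theta\ge c(r/\ell)^6u^{-8}$. Thus, when $M\ge c\la/u$,
\[
 \theta(r/\ell)^6M\ge c\la u^{-9}(r/\ell)^{12}\ge c\la^{1/2}.
\]
Together with Lemma~\ref{lmany}, this gives \eqref{sm2}.
\end{proof}

\section{Proof of Theorem~\ref{thmain}}\label{sec_main}

Let $\rad\cC=\max\{|x|:x\in\cC\}$. For the upper bounds we classify the cluster by its radius.

\begin{lemma}\label{lupper}
For every $j\ge0$ there is a constant $C_j$ such that $|\Delta^jq_n|\le C_jn^{-j}R_n^{-3}$ for all $n\ge1$.
\end{lemma}
\begin{proof}
Let $D_R=\{R\le\rad\cC<2R\}$ and $f_R(n)=\Pr(|\cC|=n,\ D_R)$. By \eqref{neartail} at radius $2R$, and since $\Pr(D_R)\le\pi(R)$, there is a constant $b\in(0,1]$ such that, with $h=b/s(R)$,
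\[
 \E[e^{2h|\cC|};D_R]\le C\pi(R).
\]
Both $D_R$ and $|\cC\setminus\cC_R|$ are $\cG_R$-measurable. So, for $z=h+it$ with $|t|\le\pi$, Theorem~\ref{thsmooth} and the Cauchy--Schwarz inequality give
\begin{align*}
 \bigl|\E[e^{z|\cC|};D_R]\bigr|&\le\E[e^{h|\cC|}\Psi;D_R]
 \le\bigl(C\pi(R)\,\E[\Psi;A_R]\bigr)^{1/2}\\
 &\le C\pi(R)\exp\bigl(-c(|t|s(R))^\gamma\bigr).
\end{align*}
By Fourier inversion,
\[
 \Delta^jf_R(n)=\frac1{2\pi}\int_{-\pi}^{\pi}(e^{-z}-1)^je^{-zn}\,\E[e^{z|\cC|};D_R]\,dt.
\]
Since $|e^{-z}-1|\le h+|t|$ and $\pi(R)/s(R)=R^{-3}$, it follows that
\begin{equation}\label{fR}
 |\Delta^jf_R(n)|\le C_jR^{-3}s(R)^{-j}e^{-bn/s(R)}.
\end{equation}

For $n\ge2$, the probability $q_n$ is the sum of $f_R(n)$ over $R=1,2,4,\ldots$. If $R\ge R_n$, then $s(R)\ge cn$, so these terms contribute at most $C_jn^{-j}R_n^{-3}$ to $|\Delta^jq_n|$. If $R<R_n$, put $y=R_n/R$. By \eqref{sgrow}, the right-hand side of \eqref{fR} is at most
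\[
 C_jn^{-j}R_n^{-3}\,y^{3+3j}e^{-cy^2},
\]
and the last two factors have bounded sum over dyadic $R$. The case $n=1$ is trivial.
\end{proof}

Smoothness alone does not prevent $q_n$ from being very small for some $n$, so the lower bound needs a further argument. We first use Theorem~\ref{thsmooth} to find an interval of values, of length proportional to $n$, each of which is taken by $|\cC_R|$ with conditional probability at least $1/n$. We then seal dead ends outside $B(R)$ until the rest of the cluster has a size that matches this interval.

\begin{lemma}\label{llower}
We have $q_n\ge c\pi(R_n)/n$ and $Q_n\ge c\pi(R_n)$ for all $n\ge1$.
\end{lemma}
\begin{proof}
Since every $q_n$ is positive, we may assume that $n$ is large. We shall choose constants $L$, $\eps$, $\eta$ and $\xi$, in this order and independently of $n$.

By \eqref{lowtail} and \eqref{sgrow}, there is an integer $L_1\ge1$ such that $\Pr(|\cC|\ge2n\mid A_{L_1R_n})\ge1/2$. By \eqref{arm}, there is an $L$ with $\pi(LR_n)\le\pi(L_1R_n)/4$. Hence the event
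\[
 G=\{|\cC|\ge2n,\ R_n\le\rad\cC<LR_n\}
\]
has probability at least $6g$, where $g=c_0\pi(R_n)$ for some constant $c_0>0$. In particular, $Q_n\ge c\pi(R_n)$.

\medskip\noindent\emph{Step 1: the cluster near the origin.}
Let $R=\lfloor\eps R_n\rfloor$. By \eqref{neartail}, \eqref{arm} and \eqref{sgrow}, if $\eps$ is small enough then
\begin{equation}\label{bad1}
 \Pr\bigl(|\cC\cap B(2R)|\ge n/4\bigr)\le C\eps^{-1}\pi(R_n)\exp(-c\eps^{-2})\le g/2.
\end{equation}
Fix such an $\eps$. From now on, constants may depend on $L$ and $\eps$. In particular $s(R)\asymp n$ and $\pi(R)\asymp g$.

Let $\psi(k)=\Pr(|\cC_R|=k\mid\cH_R)$. The edges not in $B(R)$ are independent of those in $B(R)$, so this is also the conditional probability given $\cG_R$. By Fourier inversion, for every $k$ we have
\[
 |\psi(k+1)-\psi(k)|\le\Lambda,\hbox{\quad where\quad}
 \Lambda=\int_{-\pi}^{\pi}|t|\,\bigl|\E[e^{it|\cC_R|}\mid\cH_R]\bigr|\,dt.
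\]
Theorem~\ref{thsmooth} with $h=0$ gives $\E[\Lambda;A_R]\le Cg/n^2$. So we may fix $\eta>0$ such that
\[
 \Pr\bigl(A_R,\ \Lambda>1/(\eta n^2)\bigr)\le g.
\]
Let $H\in\cH_R$ be the event that $\Lambda\le1/(\eta n^2)$ and $\sum_{k<n/4}\psi(k)\ge1/2$. By \eqref{bad1} and Markov's inequality, the second of these conditions fails with probability at most $g$. Thus
\begin{equation}\label{bad2}
 \Pr(A_R\setminus H)\le2g.
\end{equation}
On $H$ there is an $\cH_R$-measurable integer $k_0$ with $1\le k_0<n/4$ and $\psi(k_0)\ge2/n$. Then $\psi(k)\ge1/n$ whenever $|k-k_0|\le\eta n$.

Let $Z=|\cC\setminus\cC_R|$, and consider the event
\[
 H'=H\cap\{|Z-(n-k_0)|\le\eta n\}.
\]
This event is in $\cG_R$, so
\begin{equation}\label{target}
 q_n\ge\E[\psi(n-Z);H']\ge\Pr(H')/n.
\end{equation}
It remains to show that $\Pr(H')\ge cg$.

\medskip\noindent\emph{Step 2: the cluster further out.}
For a small constant $\xi>0$, set $\ell=\lfloor\xi R\rfloor$ and $r=\lfloor\xi^2R\rfloor$. We use the terminology of Section~\ref{sec_dead} with these new values, and redefine
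\[
 \cX=\{x\in(2r+1)\ZZ^3:\ 3R/2<|x|\le LR_n+r\}.
\]
Then $|\cX|\le C\xi^{-6}$. The inner boxes cover $B(LR_n)\setminus B(2R)$, and the outer boxes are disjoint from $B(R)$. Since $s(\ell)\le C\xi^2n$, inequality \eqref{fartail} shows that, for $\xi$ small enough,
\begin{equation}\label{bad3}
 \Pr\Bigl(\max_{x\in\cX}|\cC\cap B(x,\ell)|>\eta n\Bigr)\le C\xi^{-6}g\exp(-c\eta\xi^{-2})\le g.
\end{equation}

Let $V$ be the number of vertices of $\cC$ in inner boxes of forks $x\in\cX$. If $v\in B(x,r)$ is counted by $V$, then the four events
\[
 A_{R/2},\qquad B(x,\ell)\lr S(x,R/2),\qquad x\hbox{ is a fork},\qquad v\lr S(v,r)
\]
all hold. They depend on disjoint sets of edges. By \eqref{arm} and \eqref{fork}, the probability that they all hold is at most
\[
 C\pi(R)\cdot\frac{\pi(R)}{\pi(\ell)}\cdot\Bigl(\frac{\pi(\ell)}{\pi(r)}\Bigr)^2\cdot\pi(r)\le C\xi^\kappa\pi(R)^2.
\]
There are at most $CR^3$ vertices $v$ to consider, so $\E V\le C\xi^\kappa ng$. For $\xi$ small enough, therefore,
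\begin{equation}\label{bad4}
 \Pr(V>n/4)\le g.
\end{equation}

Fix $\xi$. Let $G'$ be obtained from $G$ by removing the four exceptional events in \eqref{bad1}, \eqref{bad2}, \eqref{bad3} and \eqref{bad4}. Then $\Pr(G')\ge g$, and $G'\subseteq H$ since $G\subseteq A_R$.

\medskip\noindent\emph{Step 3: pruning.}
Fix an ordering of $\cX$, and take independent random maps $T_x$, $x\in\cX$, as in Lemma~\ref{lseal}. For $J\subseteq\cX$, let $\omega_J$ be the result of applying to $\omega$ the maps $T_x$ with $x\in J$, in order. For each fixed $J$, the law of $\omega_J$ is at most $2^{|J|}\Pr$. These maps change no edge in $B(R)$, so they preserve $\cC_R$, $H$ and $k_0$.

We claim that if $\omega\in G'$, then $\omega_J\in H'$ for some $J$. Let $x_1,\ldots,x_m$ be the members of $\cX$ that are dead ends in $\omega$, listed in order. Let $\omega_i=\omega_{\{x_1,\ldots,x_i\}}$, and let $Z_i$ be the value of $Z$ in $\omega_i$. The configurations $\omega_i$ decrease with $i$, so $x_i$ is still a dead end in $\omega_{i-1}$. By Lemma~\ref{llocal}, sealing it changes $\cC$ only within $B(x_i,\ell)$. Hence
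\[
 0\le Z_{i-1}-Z_i\le\eta n.
\]
At the start, $Z_0\ge2n-n/4>n$. At the end every $x_i$ is sealed, so the cluster is contained in the union of $B(2R)$ and the inner boxes of the original forks. Thus $Z_m\le n/4+n/4$. Since $3n/4<n-k_0<n$, some $Z_i$ is within $\eta n$ of $n-k_0$, proving the claim.

A union bound over all subsets $J$ now gives
\[
 g\le\Pr(G')\le\sum_{J\subseteq\cX}\Pr(\omega_J\in H')\le3^{|\cX|}\,\Pr(H').
\]
As $|\cX|$ is bounded independently of $n$, the lemma follows from \eqref{target}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmain}]
Recall that $\pi(R_n)/n\asymp R_n^{-3}$. Lemma~\ref{lupper} with $j=0$, Lemma~\ref{llower} and \eqref{Qup} give \eqref{main1}. Then \eqref{main2} follows from Lemma~\ref{lupper}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cexp}]
By \eqref{arm} we have $cR^{3-a}\le s(R)\le CR^{3-\kappa}$. So \eqref{main1} gives
\[
 cn^{-3/(3-a)}\le q_n\le Cn^{-3/(3-\kappa)},
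\]
which proves the first statement since $0<\kappa\le a<1$.

By \eqref{main1}, the first two relations are equivalent, with $\tau=2+1/\delta$, and the first is equivalent to $R_n=n^{(\tau-1)/3+o(1)}$. By \eqref{sgrow}, this in turn is equivalent to $s(R)=R^{3/(\tau-1)+o(1)}$. That is the third relation, with $3-\rho=3/(\tau-1)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cllt}]
Let $x$ range over a compact subset of $(0,\infty)$. By Theorem~\ref{thmain} and \eqref{Rgrow}, the function $nq_{\lfloor xn\rfloor}/Q_n$ is bounded above and away from zero, and its difference quotients of each order, with step $1/n$, are bounded uniformly in $n$. The Arzel\`a--Ascoli theorem and a diagonal argument give a smooth positive subsequential limit $f$. For $x\ge1$ we have
\[
 Q_{\lceil xn\rceil}/Q_n\le C(R_n/R_{\lceil xn\rceil})^\kappa\le Cx^{-\kappa/3},
\]
so no mass escapes to infinity, and $\int_1^\infty f=1$.

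If $Q_n$ is regularly varying with index $-1/\delta$, then every such limit satisfies $\int_x^\infty f=x^{-1/\delta}$ for $x\ge1$. Hence $f(1)=1/\delta$ for every subsequential limit, which says that $nq_n/Q_n\to1/\delta$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BC1} J.~van den Berg and R.~Conijn, On the size of the largest cluster in 2D critical percolation, arXiv:1208.4014.

\bibitem{BC2} J.~van den Berg and R.~Conijn, The gaps between the sizes of large clusters in 2D critical percolation, arXiv:1310.2019.

\bibitem{BFR} B.~Bollob\'as, J.A.~Fill and O.~Riordan, A local limit theorem for QuickSort key comparisons via multi-round smoothing, preprint (2017).

\bibitem{BR} B.~Bollob\'as and O.~Riordan, Counting dense connected hypergraphs via the probabilistic method, \emph{Random Structures Algorithms} \textbf{53} (2018), 185--220.

\bibitem{BCKS} C.~Borgs, J.T.~Chayes, H.~Kesten and J.~Spencer, Uniform boundedness of critical crossing probabilities implies hyperscaling, \emph{Random Structures Algorithms} \textbf{15} (1999), 368--413.

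\bibitem{Feng} Y.~Feng, Polynomial decay of the one-arm probability for critical percolation in dimensions three and higher, arXiv:2612.24674.

\bibitem{Fisher} M.E.~Fisher, The theory of condensation and the critical point, \emph{Physics} \textbf{3} (1967), 255--283.

\bibitem{Grimmett} G.~Grimmett, \emph{Percolation}, second edition, Springer, 1999.

\bibitem{GLZ} H.~Guo, X.~Li and Y.~Zeng, Quasi-multiplicativity and scaling relations in three-dimensional critical percolation, arXiv:2612.50439.

\bibitem{HS} T.~Hara and G.~Slade, The scaling limit of the incipient infinite cluster in high-dimensional percolation. I, \emph{J.\ Statist.\ Phys.} \textbf{99} (2000), 1075--1168; II, \emph{J.\ Math.\ Phys.} \textbf{41} (2000), 1244--1293.

\bibitem{Hutchcroft} T.~Hutchcroft, Power-law bounds for critical long-range percolation below the upper-critical dimension, \emph{Probab.\ Theory Related Fields} \textbf{181} (2021), 533--570.

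\bibitem{Kesten} H.~Kesten, A scaling relation at criticality for 2D-percolation, in \emph{Percolation Theory and Ergodic Theory of Infinite Particle Systems}, Springer, 1987, 203--212.

\bibitem{Madras} N.~Madras, A pattern theorem for lattice clusters, \emph{Ann.\ Comb.} \textbf{3} (1999), 357--384.

\bibitem{Neroli} Z.~Neroli, Iterated graph systems (II): Bernoulli percolation and critical-exponent universality classes on hierarchical lattices, arXiv:2610.10469.

\bibitem{Stauffer} D.~Stauffer, Scaling theory of percolation clusters, \emph{Phys.\ Rep.} \textbf{54} (1979), 1--74.

\bibitem{WZZGD} J.~Wang, Z.~Zhou, W.~Zhang, T.M.~Garoni and Y.~Deng, Bond and site percolation in three dimensions, \emph{Phys.\ Rev.\ E} \textbf{87} (2013), 052107.

\end{thebibliography}
\end{document}
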